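\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\title{\bf The section problem on normal subgroups of the Mapping Class Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\HH{{\bf H}}
\def\LL{{\cal L}}
\def\EE{{\cal E}}
\def\MCG{{\rm MCG}}
\newcommand{\Sec}[1]{\bigskip\bigskip\noindent{\large{\bf #1}}\par\nopagebreak\bigskip}
\newcommand{\Sub}[1]{\bigskip\noindent{\bf #1}\par\nopagebreak\medskip}
\newcommand{\Stat}[2]{\bigskip\noindent{\sc #1:}\enskip{\it #2}\par\bigskip}
\newcommand{\Proof}{\noindent{\it Proof.}\enskip}
\newcommand{\Qed}{\hfill$\Box$\par\bigskip}
\newcommand{\Item}[1]{\par\smallskip\noindent#1\enskip\enskip}

\begin{document}
\maketitle

\noindent{\large{\bf Abstract:}} Let $N$ be a normal subgroup of the Mapping Class Group of a closed surface of genus $g$. We prove that $N$ cannot be realized by homeomorphisms as soon as it contains a non trivial element supported in a subsurface with connected boundary and of genus at most $g/16$. In large genus this applies to the Johnson kernel, to every term of the Johnson filtration and to the normal closure of any non trivial power of a non separating Dehn twist. The proof uses neither torsion nor characteristic classes. We associate to a realization an invariant family of lines in the universal covering space, and we study the order in which these lines reach a circle of prime ends.

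\bigskip
\noindent{\bf Mathematics Subject Classification (2020):}\enskip 37E30, 57K20, 37E45

\bigskip
\noindent{\bf Key-words:}\enskip Mapping class group, section problem, normal subgroup, Johnson filtration, pseudo-Anosov map, prime end.

\Sec{0. Introduction}

Let $M$ be an orientable closed surface of genus $g\geq 2$, and let
$${\cal P}:{\rm Homeo}_+(M)\to\MCG(M)$$
be the morphism that sends an orientation preserving homeomorphism to its isotopy class. A subgroup $N$ of $\MCG(M)$ is {\it realizable} if there is a {\it section} over $N$, that is, a morphism $\EE:N\to{\rm Homeo}_+(M)$ such that ${\cal P}\circ\EE={\rm Id}_N$. The section problem, as formulated by Farb (\cite{Fa}, Problem 6.5), is to determine the realizable subgroups.

The whole group is not realizable. This was proved by Markovic \cite{Mark} for $g\geq 6$ and by Markovic and Saric \cite{MarkS} for $g\geq2$. Simpler proofs are due to Le Calvez \cite{L} and to Chen and Salter \cite{ChS}. All of them use elements of finite order. Le Calvez undertook his simplification in the hope that it would help with subgroups of finite index, which Morita \cite{Mor} had treated, in large genus, for diffeomorphisms of class $C^2$. For subgroups of infinite index, the closest earlier result is the theorem of Chen and Markovic \cite{ChM}: if $g\geq 6$, the Torelli group has no section with values in the area preserving homeomorphisms. We refer to \cite{MaT} for a survey.

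We will see that a normal subgroup may be very much smaller than these groups and still fail to be realizable. A single element with small support is enough.

\Stat{Theorem A}{Let $M$ be an orientable closed surface of genus $g$ and $N$ a normal subgroup of $\MCG(M)$. Suppose that $N$ contains a non trivial element supported in a subsurface of genus $k\geq 1$ with one boundary component, and that $g\geq 16k$. Then there is no morphism
$$\EE:N\to{\rm Homeo}_+(M)$$
such that ${\cal P}\circ\EE={\rm Id}_N$. The same is true for every subgroup of finite index of $N$.}

Recall that the {\it Johnson filtration} consists of the kernels of the outer actions of $\MCG(M)$ on the quotients of $\pi_1(M)$ by the terms of its lower central series. It begins with the Torelli group and the Johnson kernel, and its intersection is trivial.

\Stat{Corollary B}{The following groups are not realizable, and neither are their subgroups of finite index:
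\Item{{\bf i)}} for $g\geq 32$, every term of the Johnson filtration, and every term of the lower central series or of the derived series of the Torelli group;
\Item{{\bf ii)}} for $g\geq 16$ and every $m\geq1$, the group generated by the $m$-th powers of the Dehn twists about non separating curves;
\Item{{\bf iii)}} for $g\geq 16$, every normal subgroup $N$ such that $\MCG(M)/N$ contains no free group of rank two.}

The case of a finite quotient in {\bf iii)} answers, for $g\geq 16$, the question about subgroups of finite index that is raised in \cite{Fa} and \cite{L}. Let us make two remarks on the hypothesis of Theorem A.

\Item{-} Some condition on the supports is necessary. Dahmani, Guirardel and Osin \cite{DGO} have constructed non trivial normal subgroups that are free, hence realizable. Further examples of this kind are given by Clay, Mangahas and Margalit \cite{CMM}. The normal subgroups containing an element of small support were singled out by Brendle and Margalit \cite{BM}, who proved that they are algebraically rigid.

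\Item{-} The constant $16$ is the one that our configuration of arcs requires, and we do not claim that it is optimal. The method says nothing in genus less than $16$.

\bigskip
Let us explain the ideas of the proof. The argument of \cite{ChM} uses the fact that a power of a Dehn twist is a product of commutators in its centralizer. We have no such relation at our disposal. We keep from \cite{Mark} the principle that a homeomorphism isotopic to a hyperbolic map of a subsurface constrains everything that commutes with it, and from \cite{L} the use of a circle of prime ends. Upper semi-continuous decompositions will not be needed.

Suppose that $\EE$ exists. We choose disjoint subsurfaces of genus $k$, called holes. An arc joining two holes determines a subsurface of genus $2k$, which supports pseudo-Anosov elements of $N$. In Section 1 we use them to associate to every lift of the arc a family of lines in the universal covering space. These families are permuted by the group, and disjoint arcs give disjoint lines.

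In Section 2 we consider the arcs that join a base point to the holes while staying on one side of a separating curve. They are totally ordered. We prove that one can go from such an arc to any larger one by an {\it increasing} sequence of arcs, each disjoint from the next. This forces many more pairs of lines to be disjoint.

In Section 3 we associate to each side of a separating curve an invariant domain $\Omega$. The main result is that the lines that cross the curve reach the prime ends of $\Omega$ in the order of their starting points, wherever they go afterwards.

In Section 4 we take two curves that cross, their domains $\Omega$ and $\Omega'$, and a line that starts in $\Omega\cap\Omega'$ and crosses both curves. We prove that this line must leave $\Omega'$ strictly before it leaves $\Omega$. The situation being symmetric, this is a contradiction.

\bigskip
In all the article, $N$, $k$ and $g$ satisfy the hypotheses of Theorem A, and $\EE$ is supposed to be a section over $N$. We identify the universal covering space of $M$ with the hyperbolic plane $\HH$, and write $\overline\HH=\HH\cup\partial\HH$ for the closed disk. Unless otherwise stated, closures of subsets of $\HH$ are taken in $\overline\HH$. A lift $F$ of a homeomorphism of $M$ is a quasi-isometry and extends to $\overline\HH$. If $\ell$ is a geodesic, $F_\#\ell$ denotes the geodesic joining the images of its ends. The standard facts about arcs, curves and mapping classes that we use can be found in \cite{FaM}.

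\Sec{1. The lines defined by a section}

\Sub{Holes, gaps and edges}

Fix pairwise disjoint compact subsurfaces of $M$, each of genus $k$ with one boundary component. We call them the {\it holes}; there will be fourteen of them. Let $\Sigma$ be the closure of their complement. We choose the hyperbolic metric so that $\partial\Sigma$ is geodesic, and we fix a connected component $\widetilde\Sigma$ of the preimage of $\Sigma$ in $\HH$. Every boundary line of $\widetilde\Sigma$ cuts off a closed arc of $\partial\HH$, on the side opposite to $\widetilde\Sigma$. These arcs are pairwise disjoint, and we call them the {\it gaps}.

An {\it edge} is a pair $(\alpha,\beta)$ of gaps whose boundary lines are joined by a lift of a simple arc of $\Sigma$ that connects two distinct holes. Two edges are {\it independent} if the four holes are distinct and the two arcs can be chosen disjoint.

Take a class $\varphi\in N$ that has a representative preserving $\Sigma$, and a lift of this representative that preserves $\widetilde\Sigma$. There is a unique lift of $\EE(\varphi)$ with the same values on $\partial\HH$. The homeomorphisms of $\overline\HH$ obtained in this way form a group $G$. It acts on the gaps and on the edges, and it preserves independence.

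A {\it line along} $(\alpha,\beta)$ is a properly embedded line $\lambda\subset\HH$ such that one end accumulates only on $\alpha$ and the other one only on $\beta$. Its complement has two connected components. We write $\lambda^+$ for the one that is adjacent to the open arc of $\partial\HH$ going counterclockwise from $\alpha$ to $\beta$, and $\lambda^-$ for the other one.

The goal of this section is the following result.

\Stat{Proposition 1.1}{One can associate to every edge $e=(\alpha,\beta)$ a non empty set $\LL(e)=\LL(\alpha,\beta)=\LL(\beta,\alpha)$ of lines along $e$, in such a way that:
\Item{{\bf i)}} $F(\LL(e))=\LL(F(e))$ for every $F\in G$;
\Item{{\bf ii)}} if $e$ and $e'$ are independent, every line of $\LL(e)$ is disjoint from every line of $\LL(e')$.}

\Sub{The function defined by a pseudo-Anosov element}

Fix an edge $e=(\alpha,\beta)$. Let $Y\subset M$ be a regular neighborhood of the union of the corresponding arc and of its two holes. It has genus $2k$ and connected boundary. Let $S$ be the compact set of geodesics that join $\alpha$ to $\beta$. We regard a measured lamination as a locally finite measure on the space of geodesics of $\HH$, invariant by the deck transformations.

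If $\psi$ is supported in $Y$ and is pseudo-Anosov on $Y$, there are $\theta>1$ and a measured lamination $\mu$ carried by $Y$, unique up to a factor and without atoms, such that $\psi_*\mu=\theta^{-1}\mu$. We say that $\psi$ is {\it adapted} to $e$ if moreover $\psi\in N$ and $\mu(S)>0$. In this case we normalize $\mu$ by $\mu(S)=1$.

\Stat{Lemma 1.2}{Every edge has an adapted element.}

\Proof The element given by the hypothesis of Theorem A has a conjugate supported in a subsurface of genus $k$ of $Y$. This conjugate has infinite order in the mapping class group of the interior of $Y$. So the elements of $N$ supported in $Y$ define an infinite normal subgroup of that group. By a theorem of Ivanov (\cite{Iv}, Chapter 7), every infinite normal subgroup contains a pseudo-Anosov class. Let $\psi\in N$ be such an element and $\mu$ its lamination.

Let $\gamma\subset Y$ be a simple closed curve made of an essential arc in each of the two holes and of two parallel copies of the arc of $e$. One of its lifts has one end in the interior of $\alpha$ and the other one in the interior of $\beta$. Write $T$ for the Dehn twist about $\gamma$. As $\mu$ fills $Y$, the laminations $T^n_*\mu$ converge projectively to $\gamma$. So $T^n_*\mu(S)>0$ if $n$ is large, and $T^n\psi T^{-n}$ is adapted. \Qed

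The construction that follows is a form of the shadowing arguments of Franks \cite{Fr}, Handel \cite{Ha} and Fathi \cite{Fat}. Fix an adapted element $\psi$. For $\varphi\in N$, choose a lift $F$ of $\EE(\varphi)$ and set
$$u_\varphi(z)=\mu\left(\{\ell\in S\,\vert\, F(z)\in (F_\#\ell)^+\}\right),$$
where $(F_\#\ell)^+$ is the open half-plane adjacent to the image by $F$ of the arc at infinity of $\ell^+$. This does not depend on the lift. The function $u_\varphi$ is continuous on $\HH$, because $\mu$ has no atoms and a point lies on at most one leaf of a lamination. It is equal to $1$ near every point of the open counterclockwise arc from $\alpha$ to $\beta$, and to $0$ near every point of the opposite open arc. So it extends continuously to $\overline\HH\setminus(\alpha\cup\beta)$.

\Stat{Lemma 1.3}{For every $\chi\in N$ there is a constant $C$ with the following property: if $\varphi\in N$ satisfies $\varphi_*\mu=t\mu$, then $\vert u_{\chi\varphi}-u_\varphi\vert\leq Ct$.}

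\Proof Let $F'$ be a lift of $\EE(\chi)$. It is a quasi-isometry. By the Morse lemma there is $r>0$ such that, if a point $w$ is at distance more than $r$ from a geodesic $\ell$, then $w$ and $F'(w)$ lie on corresponding sides of $\ell$ and $F'_\#\ell$. Therefore $\vert u_{\chi\varphi}(z)-u_\varphi(z)\vert$ is at most the measure, for $\varphi_*\mu=t\mu$, of the set of geodesics that meet the closed ball of radius $r$ centered at $F(z)$. The $\mu$-measure of such a set is bounded independently of the center, because $M$ is compact. \Qed

We deduce that $\vert u_{\psi^{n+1}}-u_{\psi^n}\vert\leq C\theta^{-n}$. So the sequence $(u_{\psi^n})_{n\geq0}$ converges uniformly to a continuous function
$$u=u^{e,\psi}:\overline\HH\setminus(\alpha\cup\beta)\to[0,1],$$
which is equal to $0$ and $1$ respectively on the two arcs of $\partial\HH\setminus(\alpha\cup\beta)$.

\bigskip
\noindent{\it Proof of Proposition 1.1.}\enskip Define $\LL(e)$ as the set of lines along $e$ that are included in $\{0<u^{e,\psi}<1\}$ for some adapted $\psi$. Exchanging $\alpha$ and $\beta$ replaces $u$ with $1-u$, and does not change this set.

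Let us prove that it is not empty. Approximate $u$ on $\HH$, within $1/10$, by a smooth function, and consider the level set of a regular value close to $1/2$. It is a closed one dimensional submanifold of $\HH$, included in $\{0<u<1\}$, that accumulates only on $\alpha\cup\beta$. A transverse path joining the two arcs of $\partial\HH\setminus(\alpha\cup\beta)$ meets it an odd number of times, and so meets one of its components an odd number of times. This component is a line along $e$.

Let $F\in G$ be a lift of $\EE(\chi)$. The element $\chi\psi\chi^{-1}$ is adapted to $F(e)$. The $n$-th approximation of $u^{F(e),\chi\psi\chi^{-1}}$, evaluated at $F(z)$, is $u_{\chi\psi^n}(z)$, which tends to $u(z)$ by Lemma 1.3. Thus $u^{F(e),\chi\psi\chi^{-1}}\circ F=u^{e,\psi}$, and {\bf i)} follows.

Finally let $e=(\alpha,\beta)$ and $e'=(\alpha',\beta')$ be independent. The two pairs of gaps do not separate each other, so we can suppose that $\alpha,\alpha',\beta',\beta$ are in counterclockwise order. Let $\psi$ and $\psi'$ be adapted elements, and use primes for the objects attached to $e'$. The supports being disjoint, $\psi$ and $\psi'$ commute, and each one preserves the measured lamination of the other. Set $\varphi_n=\psi'^n\psi^n=\psi^n\psi'^n$. Applying Lemma 1.3 $n$ times, one gets $\vert u_{\varphi_n}-u_{\psi^n}\vert\leq Cn\theta^{-n}$. So $u_{\varphi_n}$ tends to $u$, and likewise $u'_{\varphi_n}$ tends to $u'$.

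For all $\ell\in S$ and $\ell'\in S'$ one has $\ell'^+\subset\ell^+$, and this inclusion persists when one applies $F_\#$, for a lift $F$ of $\EE(\varphi_n)$. So $u'_{\varphi_n}(z)>0$ implies $u_{\varphi_n}(z)=1$. In the limit, $u'(z)>0$ implies $u(z)=1$. This proves {\bf ii)}. \Qed

We will write $(\alpha,\beta)\ll(\alpha',\beta')$ if $\alpha,\alpha',\beta',\beta$ are distinct and in counterclockwise order, and if every $\lambda\in\LL(\alpha,\beta)$ is disjoint from every $\lambda'\in\LL(\alpha',\beta')$. In that case one has
$$\overline{\lambda^-}\cap\overline{\lambda'^+}=\emptyset.$$
The sets $\LL(e)$ being non empty, the relation $\ll$ is transitive.

\Sec{2. Increasing chains of tethers}

\Sub{Sectors and tethers}

Fix a point $o$ in the interior of $\Sigma$ and a lift $\widetilde o\in\widetilde\Sigma$. A {\it sector} is a compact subsurface $V\subset M$ bounded by one simple closed curve, such that:
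\Item{-} $\partial V$ contains $o$, lies in the interior of $\Sigma$, and is not isotopic to the boundary of a hole;
\Item{-} both $V$ and the opposite subsurface $V^*=M\setminus{\rm Int}(V)$ contain a hole.

\medskip
The ends of the lift of $\partial V$ through $\widetilde o$ bound two open arcs of $\partial\HH$. We write $J_V$ for the one that is on the side of $V$, and we order it counterclockwise. We write $\delta=\delta_V$ for the generator of the group of deck transformations preserving this lift that moves the points of $J_V$ forward.

Consider a simple arc in $V\cap\Sigma$ that goes from $o$ to a hole and meets $\partial V\cup\partial\Sigma$ only at its ends. Its lift from $\widetilde o$ determines a gap included in $J_V$. Such a gap is a {\it tether} of $V$. Two arcs define the same tether exactly when they are isotopic, the final end being free on the boundary of the hole, and we use the same letter for an arc and its tether. The tethers of $V$ are totally ordered by their position in $J_V$. This is the classical order of Nielsen and Thurston (see \cite{SW}). Two distinct tethers with disjoint interiors are in the order in which they leave $o$.

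The Dehn twist about a curve inside $V$ parallel to $\partial V$ acts on the tethers of $V$ as $\delta^{\pm1}$. In particular $\delta$ preserves the set of tethers, and its orbits are unbounded in both directions.

We write $\alpha\to\beta$, and speak of a {\it step}, if $\alpha<\beta$ and if these tethers are represented by arcs that end on distinct holes and meet only at $o$. By sliding the origin of $\alpha$ once around $\partial V$, one sees that
$$\alpha\to\beta\iff\beta\to\delta\alpha.$$
A {\it chain} from $\alpha$ to $\beta$ is a sequence of steps $\alpha=\alpha_0\to\alpha_1\to\dots\to\alpha_n=\beta$.

If $V\cap\Sigma$ is planar, the next result is a form of Dehornoy's comparison property for braids (\cite{De}, \cite{FGRRW}). An analogous statement for properly embedded arcs is proved by Honda, Kazez and Mati\'c \cite{HKM}. We use a similar surgery, but we have to make sure that our arcs can reach a hole.

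\Stat{Proposition 2.1}{Let $V$ be a sector that contains at least three holes, and $\alpha<\beta$ two tethers of $V$. For every large enough $n$, there is a chain of $n$ steps from $\alpha$ to $\beta$. In particular, there is a tether between $\alpha$ and $\beta$.}

\Proof We collapse each hole to a marked point. If $\alpha\to\beta$, the complement of $\alpha\cup\beta$ in the interior of $V$ is connected. So there is an arc $\gamma$ to a third hole such that $\alpha\to\gamma\to\beta$. Thus a chain can always be lengthened by one step, and it is sufficient to find one chain.

\medskip
{\it First suppose that $\alpha$ and $\beta$ have disjoint interiors.} If their holes are distinct, they form a step. Otherwise $\alpha\cup\beta$ is a simple closed curve. Let $R$ be the component of its complement that contains the angle at $o$ between $\alpha$ and $\beta$. If $R$ contains a hole, which is the case when the curve is non separating, an arc $\gamma$ in $R$ to this hole gives $\alpha\to\gamma\to\beta$. If not, $R$ is bounded by $\alpha\cup\beta$ and has positive genus, because $\alpha\neq\beta$. Choose a non separating arc $\gamma$ of $R$ with the same ends as $\alpha$. Then $\alpha<\gamma<\beta$, the curves $\alpha\cup\gamma$ and $\gamma\cup\beta$ are non separating, and we apply the previous case twice.

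\medskip
{\it The general case.} We argue by induction on the minimal number $i$ of common points of $\alpha$ and $\beta$ other than $o$, a common final end being counted. Take arcs that realize this minimum. Then a lift of $\alpha$ and a lift of $\beta$ meet at most once, and $\beta$ leaves $o$ after $\alpha$. We call {\it positive} the side of $\alpha$ on which $\beta$ starts. We can suppose that the interiors meet, and we write $x$ for the first intersection point along $\beta$. We will use the following observation.

\medskip
\noindent$(*)$\enskip {\it Let $\gamma$ be a tether whose interior is disjoint from $\alpha$ and which leaves $o$ between $\alpha$ and $\beta$. If its lift from $\widetilde o$ does not cross the lift of $\beta[o,x]$ from $\widetilde o$, then $\alpha\leq\gamma\leq\beta$.}

\medskip
Indeed, at the end of $\beta[o,x]$ the lift of $\beta$ crosses a lift of $\alpha$ and never comes back. The lift of $\gamma$ does not cross this lift of $\alpha$. So it does not cross the lift of $\beta$ at all.

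\medskip
{\it Case 1: $\beta$ arrives at $x$ on the negative side of $\alpha$.} Let $\gamma$ follow $\beta$ until $x$, then $\alpha$ until its end. After a small push, $\gamma$ satisfies the hypotheses of $(*)$ and has at most $i-1$ common points with $\beta$. By minimality of $i$, it is different from $\alpha$. There is a chain from $\alpha$ to $\gamma$ by the first part of the proof. Either $\gamma=\beta$, or there is a chain from $\gamma$ to $\beta$ by induction.

\medskip
In the remaining cases $\beta$ arrives on the positive side. Let $\omega$ be the simple closed curve $\alpha[o,x]\cup\beta[o,x]$. Let $R$ be the component of the complement of $\alpha\cup\beta[o,x]$ that contains the angle at $o$ between $\alpha$ and $\beta$. If $\omega$ is non separating, $R$ is the whole complement. Otherwise $R$ is bounded by $\omega$, and just after $x$ both $\alpha$ and $\beta$ are outside $R$.

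\medskip
{\it Case 2: $R$ contains a hole.} The $i$ common points delimit $i-1$ consecutive sub-arcs of $\beta$. They may be followed by a last sub-arc, which ends on a marked point not on $\alpha$ and so disconnects nothing. Any hole of $R$ can therefore be reached from the angle at $o$ by a simple arc $\gamma$ in $R$ that crosses each of the $i-1$ sub-arcs at most once and does not cross the last one.

If $\omega$ is non separating, we choose a hole different from those of $\alpha$ and $\beta$. If $\omega$ is separating, the sub-arc that follows $x$ is outside $R$. When $i\geq2$, this saves one crossing and compensates a possible common end. When $i=1$, it shows that the hole of $\beta$ is not in $R$. In all cases $\gamma$ has at most $i-1$ common points with $\beta$. One has $\alpha\to\gamma\leq\beta$ by $(*)$, and we conclude by induction.

\medskip
{\it Case 3: $R$ contains no hole.} Then $R$ is bounded by $\omega$, and has positive genus by minimality of $i$. The set $\beta\cap R$ is a union of disjoint arcs whose ends are on $\alpha[o,x]$. We claim that there is a non separating arc $\eta$ of $R$, from $o$ to $x$, that meets $\beta$ no more often than $\alpha[o,x]$ does. If one of the arcs of $\beta\cap R$ is non separating in $R$, we follow $\alpha$ and use a parallel copy of this arc as a short cut. Otherwise, one component of $R\setminus\beta$ has positive genus. It is adjacent to $\alpha[o,x]$, and we follow $\alpha$ with a detour around a handle of this component.

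Let $\gamma$ follow $\eta$, then the rest of $\alpha$, slightly pushed to the positive side. It has at most $i$ common points with $\beta$, and it is different from $\alpha$ because $\alpha\cup\gamma$ is non separating. It crosses $\beta[o,x]$ exactly once, near $x$. As $\eta$ is not homotopic to $\beta[o,x]$, this crossing does not occur between the lifts from $\widetilde o$. So $(*)$ gives $\alpha<\gamma\leq\beta$, and the first part of the proof gives a chain from $\alpha$ to $\gamma$. If $\gamma=\beta$, or if the minimal number of common points of $\gamma$ and $\beta$ is less than $i$, we are done. Otherwise they are in minimal position and their curve $\omega$ is non separating, so that Case 2 applies to them. \Qed

\Sub{The action of $N$ on the tethers}

Consider the homeomorphisms of $M$ supported in the interior of $V\cap\Sigma$ whose class belongs to $N$, and their lifts that fix $\widetilde o$. We write $N(V)$ for the corresponding subgroup of $G$. It commutes with $\delta$ and acts increasingly on the tethers of $V$. It fixes every gap reached by an arc that meets $V$ only at $o$. Note that $N(V')\subset N(V)$ if $V'\subset V$.

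For a tether $\gamma$ of $V$, let $V_\gamma\subset V$ be the sector obtained by removing a thin neighborhood of $\gamma$ and of its hole, and keeping at $o$ the angle that follows $\gamma$. Its tethers are the $\gamma'$ such that $\gamma\to\gamma'$.

\Stat{Lemma 2.2}{Suppose that $V$ contains at least three holes and that $V\cap\Sigma$ has genus at least $k$. There exists $h\in N(V)$ such that, for all tethers $\alpha$, $\beta$ of $V$, one has $h^j\alpha>\beta$ if $j$ is large enough.}

\Proof There is a non trivial element of $N$ supported in a subsurface $Y\subset V\cap\Sigma$ of genus $k$ with connected boundary. It moves the homotopy class of some simple loop of $Y$ based on $\partial Y$. So it moves a tether that goes to $Y$, follows this loop and continues to a hole. We have found $f\in N(V)$ and a tether $\alpha$ such that $f\alpha>\alpha$.

Let $\Gamma$ be the group of homeomorphisms supported in the interior of $V$ that preserve $\Sigma$. It acts increasingly on the tethers. This action is transitive by the classification of surfaces, and it normalizes the action of $N(V)$ because $N$ is normal.

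Suppose that the $N(V)$-orbit of $\alpha$ is bounded above. The set $X$ of tethers that are less than or equal to a point of this orbit is invariant by $N(V)$. By Proposition 2.1 there is a step $\gamma\to\gamma'$ with $\gamma\in X$ and $\gamma'\notin X$. Choose $b\in\Gamma$ such that $b\alpha=\gamma$. As $bf\alpha>\gamma$, there is a step $\gamma\to\gamma_1$ with $\gamma_1\leq bf\alpha$. Both $\gamma_1$ and $\gamma'$ are tethers of $V_\gamma$. A power of the boundary twist of $V_\gamma$ sends $\gamma_1$ beyond $\gamma'$, and it fixes $\gamma$. Composing $b$ with it, we get $bfb^{-1}\gamma>\gamma'$. This contradicts the invariance of $X$.

So there is $h\in N(V)$ such that $h\alpha>\delta\alpha$. Then $h^j\delta^{-n}\alpha>\delta^{j-n}\alpha$ for all $j\geq1$ and $n\in\Z$, which proves the lemma. \Qed

\Stat{Lemma 2.3}{Suppose that $V$ contains at least four holes and that $V\cap\Sigma$ has genus at least $k$. Let $X$ be a non empty proper initial segment of the set of tethers of $V$, and let $\alpha<\alpha'$ be two tethers. There exists $f$ in the group generated by $N(V)$ and $\delta$ such that $f\alpha\in X$ and $f\alpha'\notin X$.}

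\Proof Applying a power of $\delta$, we can suppose that $\alpha\in X$ and $\delta\alpha\notin X$. Choose $\gamma$ such that $\alpha<\gamma<\alpha'$. If $\gamma\notin X$ we are done, so suppose that $\gamma\in X$. The first step of a chain from $\gamma$ to $\alpha'$ gives a tether $\gamma_1\leq\alpha'$ of $V_\gamma$. The last step $\gamma_2\to\delta\gamma$ of a chain from $\delta\alpha$ to $\delta\gamma$ gives a tether $\gamma_2\geq\delta\alpha$ of $V_\gamma$. By Lemma 2.2 there is $f\in N(V_\gamma)$ such that $f\gamma_1>\gamma_2$. Then $f\alpha<f\gamma=\gamma$ and $f\alpha'>\delta\alpha$. \Qed

\Sec{3. The domain of a sector and its prime ends}

In this section we fix a sector $V$. We suppose that each of $V$ and $V^*$ contains at least four holes and meets $\Sigma$ in a surface of genus at least $k$. We order the tethers of $V^*$ {\it clockwise}, so that $\delta=\delta_V$ moves the tethers forward on both sides.

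If $\alpha$ is a tether of $V$ and $\beta$ a tether of $V^*$, then $(\alpha,\beta)$ is an edge. A line of $\LL(\alpha,\beta)$ will be called a {\it crossing line} with {\it origin} $\alpha$.

\Stat{Lemma 3.1}{If $\alpha<\alpha'$ are tethers of $V$ and $\beta<\beta'$ are tethers of $V^*$, then $(\alpha,\beta)\ll(\alpha',\beta')$.}

\Proof Proposition 2.1 gives chains $(\alpha_i)$ from $\alpha$ to $\alpha'$ and $(\beta_i)$ from $\beta$ to $\beta'$ with the same number of steps. The arcs $\alpha_i$, $\alpha_{i+1}$, $\beta_{i+1}$, $\beta_i$ end on four distinct holes, meet only at $o$, and leave $o$ in this cyclic order. So the edges $(\alpha_i,\beta_i)$ and $(\alpha_{i+1},\beta_{i+1})$ are independent. We conclude by Proposition 1.1 and transitivity. \Qed

\Sub{Definition of the domain}

If $\alpha\to\alpha'$ is a step in $V$, then $(\alpha,\alpha')$ is an edge. A line $\nu\in\LL(\alpha,\alpha')$ will be called a {\it guard} of $V$. The arc at infinity of $\nu^+$ is included in $J_V$. Let $U$ be the union of the sets $\nu^+$, for all the guards $\nu$ of $V$. It is invariant by $\delta$, $N(V)$ and $N(V^*)$, and has the following properties.

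\Item{-} $U\cup J_V$ is a connected open subset of $\overline\HH$. Indeed, choose tethers $\alpha_1<\dots<\alpha_4$ to distinct holes, meeting only at $o$, and set $\alpha_{i+4}=\delta\alpha_i$ for $i\in\Z$. Then $\alpha_i\to\alpha_{i+2}$ for every $i$, and the open arcs between $\alpha_i$ and $\alpha_{i+2}$ cover $J_V$.

\Item{-} For every step $\alpha\to\alpha'$ there is a step $\alpha_0\to\alpha'_0$ such that $(\alpha_0,\alpha_0')\ll(\alpha,\alpha')$. It suffices to draw disjoint arcs to two other holes, leaving $o$ before $\alpha$ and after $\alpha'$. In particular, $\overline{\nu^+}\subset U\cup J_V$ for every guard $\nu$.

\Item{-} $U$ is disjoint from the analogous set for $V^*$, because the edges of a guard of $V$ and of a guard of $V^*$ are independent.

\medskip
Compactify the annulus $\HH/\langle\delta\rangle$ to a sphere by adding an end $p$ on the side of $V$ and an end $p^*$ on the side of $V^*$. The set $(U/\langle\delta\rangle)\cup\{p\}$ is open and connected. Let $K$ be the connected component of its complement that contains $p^*$. It contains a neighborhood of $p^*$, and its complement in the sphere is an open disk. We define the {\it domain} $\Omega=\Omega_V$ of $V$ as the preimage in $\HH$ of this disk. It is a simply connected open set that contains $U$ and is invariant by $\delta$, $N(V)$ and $N(V^*)$. The connectedness of $K$ gives the following fact.

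\Stat{Lemma 3.2}{No non empty compact subset of $\HH\setminus\Omega$ is open in $\HH\setminus\Omega$.}

\Proof Its projection would be open and closed in $K$, and would not contain $p^*$. \Qed

We add to the annulus $\Omega/\langle\delta\rangle$ the circle $J_V/\langle\delta\rangle$ on one side, and the circle of prime ends on the side of $K$ (see \cite{Math}). The universal covering space of this closed annulus is a strip
$$\widehat\Omega=J_V\sqcup\Omega\sqcup\R,$$
where $\delta$ acts on the line of prime ends $\R$ by $\zeta\mapsto\zeta+1$. The elements of $N(V)$ and $N(V^*)$ extend to homeomorphisms of $\widehat\Omega$ that commute with $\delta$ and are increasing on $\R$.

\Stat{Lemma 3.3}{Every $h\in N(V^*)$ has a fixed point on the line of prime ends.}

\Proof Let $\nu$ be a guard of $V$. As $h$ fixes its edge, the second property of $U$ gives a guard $\nu_0$ such that $h^n(\nu^+)\subset\nu_0^+$ for every $n\in\Z$. So the closure $C_\nu$ of $\bigcup_{n}h^n(\nu^+)$ is a compact subset of $U\cup J_V$, invariant by $h$.

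Choose a sequence of guards $(\nu_i)_{i\geq1}$ such that the $\nu_i^+$ cover $U$, beginning with finitely many whose arcs at infinity cover $J_V$ modulo $\delta$. Let $C_j$ be the subset of the sphere made of $p$ and of the projections of the $C_{\nu_i}\cap\HH$, $i\leq j$. It is compact and disjoint from $K$, and is a neighborhood of $p$ if $j$ is large. Let $W_j$ be the component of its complement that contains $K$.

The closures of the $W_j$ in the sphere form a decreasing sequence of continua. Their intersection is connected, contains $K$, and is disjoint from $(U/\langle\delta\rangle)\cup\{p\}$. So it is equal to $K$. Consequently the frontier of $W_j$, which is a non empty subset of $C_j$ invariant by $h$, is arbitrarily close to the circle of prime ends if $j$ is large. Every lift of one of its points belongs to a translate of some $C_{\nu_i}$. So its orbit by $h$ is relatively compact in $\widehat\Omega$.

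Identify $\widehat\Omega$ with $\R\times[0,1]$ in such a way that $\delta$ is the unit translation. If $h$ had no fixed point on the line of prime ends, it would change the first coordinate by at least some $\varepsilon>0$, always in the same direction, on a $\delta$-invariant neighborhood of this line. No orbit included in that neighborhood would be relatively compact. \Qed

\Sub{The order of the rays}

Let $\lambda$ be a crossing line with origin $\alpha$. It is in $\Omega$ near $\alpha$, and outside $\Omega$ near its other end. The {\it ray} $\rho(\lambda)$ is the part of $\lambda$ that precedes its first point outside $\Omega$. It is an access arc, so it converges in $\widehat\Omega$ to a prime end $\zeta(\lambda)\in\R$.

The ray divides $\Omega$ into two components $\rho(\lambda)^-$ and $\rho(\lambda)^+$. The first one is adjacent to the points of $J_V$ that precede $\alpha$ and to the prime ends less than $\zeta(\lambda)$. The second one is adjacent to the points that follow $\alpha$ and to the prime ends larger than $\zeta(\lambda)$. If two crossing lines $\lambda$, $\lambda'$ with origins $\alpha<\alpha'$ are disjoint, then $\zeta(\lambda)\leq\zeta(\lambda')$. The main result of this section is that no disjointness is needed.

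\Stat{Proposition 3.4}{If $\lambda$ and $\lambda'$ are crossing lines with origins $\alpha<\alpha'$, then $\zeta(\lambda)<\zeta(\lambda')$. Consequently $\rho(\lambda)^-\cap\rho(\lambda')^+$ is relatively compact in $\Omega$.}

\Proof By Lemma 2.2, there is $h\in N(V^*)$ whose large positive powers send any tether of $V^*$ beyond any other one. It fixes the tethers of $V$, and it fixes a prime end $\zeta_0$ by Lemma 3.3.

Let $\lambda_1$, $\lambda_2$ be crossing lines with origins $\alpha_1<\alpha_2$. By Lemma 3.1, the lines $\lambda_1$ and $h^j(\lambda_2)$ are disjoint if $j$ is large, which gives $\zeta(\lambda_1)\leq h^j(\zeta(\lambda_2))$. We deduce that
$$\zeta(\lambda_2)<\zeta_0\ \Longrightarrow\ \zeta(\lambda_1)<\zeta_0.$$
Let $X$ be the set of tethers of $V$ that are less than or equal to the origin of some crossing line with $\zeta<\zeta_0$. It is an initial segment. A crossing line whose origin is not in $X$ satisfies $\zeta\geq\zeta_0$. By the implication above, a crossing line whose origin is strictly less than an element of $X$ satisfies $\zeta<\zeta_0$. Looking at the images of one crossing line by the powers of $\delta$, one sees that $X$ is non empty and proper.

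Choose a tether $\gamma$ such that $\alpha<\gamma<\alpha'$. By Lemma 2.3 there is $f$, in the group generated by $N(V)$ and $\delta$, such that $f\gamma\in X$ and $f\alpha'\notin X$. Then
$$f(\zeta(\lambda))=\zeta(f(\lambda))<\zeta_0\leq\zeta(f(\lambda'))=f(\zeta(\lambda')),$$
and so $\zeta(\lambda)<\zeta(\lambda')$.

In the strip $\widehat\Omega$, the set $\rho(\lambda)^-$ is bounded on the right and $\rho(\lambda')^+$ is bounded on the left. Their closures have no common point in $J_V$, because $\alpha<\alpha'$, and none in $\R$, because $\zeta(\lambda)<\zeta(\lambda')$. This proves the last assertion. \Qed

\Stat{Proposition 3.5}{Let $\lambda\in\LL(\alpha,\beta)$ and $\lambda'\in\LL(\alpha',\beta')$ be crossing lines such that $\alpha'<\alpha$ and $\beta<\beta'$. Then $\overline{\lambda^-}\cap\overline{\lambda'^+}$ contains a point of $\HH\setminus\Omega$.}

\Proof Set $A=\overline{\lambda^-}$ and $B=\overline{\lambda'^+}$, and suppose that the conclusion is false. The points of $A\cap B$ at infinity lie in the closed arc of $J_V$ spanned by $\alpha'$ and $\alpha$. So $A\cap B$ is a compact subset of $\Omega\cup J_V$. Choose a $\delta$-invariant line $L\subset\Omega$, parallel to the line of prime ends and so close to it that the closed strip between them is disjoint from $A\cap B$. The closure of $L$ in $\overline\HH$ is an arc that joins the ends of $J_V$, and it is disjoint from $A\cap B$.

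Choose an increasing sequence of tethers $(\alpha_i)_{i\geq1}$ between $\alpha'$ and $\alpha$, and two tethers $\beta_-<\beta$ and $\beta_+>\beta'$ of $V^*$. Take $\lambda_i\in\LL(\alpha_i,\beta_-)$ if $i$ is odd and $\lambda_i\in\LL(\alpha_i,\beta_+)$ if $i$ is even. By Lemma 3.1, $\lambda_i$ is included in $A$ if $i$ is odd and in $B$ if $i$ is even.

Let $z_i$ be the last point of $\rho(\lambda_i)$ on $L$. The parts of $\rho(\lambda_i)$ and $\rho(\lambda_{i+1})$ that follow $z_i$ and $z_{i+1}$ are disjoint, because they lie in the strip. By Proposition 3.4 one has $\zeta(\lambda_i)<\zeta(\lambda_{i+1})$. So the sequence $(z_i)$ is monotone on $L$, and converges in $\overline L$. Its limit belongs to $A\cap B$, which is a contradiction. \Qed

We end with a simple compactness argument.

\Stat{Lemma 3.6}{Let $f\in N(V)$, let $\lambda$ be a crossing line and let $z\in\Omega$. Suppose that:
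\Item{{\bf i)}} the closure of the orbit of $z$ by $f$ is included in $\Omega\cup J_V$;
\Item{{\bf ii)}} this closure is disjoint from the closure of $\bigcup_{i\in\Z}f^i(\lambda)$.
\par\smallskip\noindent Then there exists $j\geq 1$ such that $z$ is on the same side of $\rho(\lambda)$ and of $\rho(f^j(\lambda))$.}

\Proof Take an accumulation point of the sequence $(f^i(z))_{i\geq0}$. It has a neighborhood whose intersection with $\HH$ is connected, included in $\Omega$ and disjoint from all the $f^i(\lambda)$. This neighborhood contains two points $f^i(z)$ and $f^{i+j}(z)$, with $j\geq 1$. They are on the same side of $\rho(f^{i+j}(\lambda))$. Apply $f^{-i}$ to the first point and $f^{-i-j}$ to the second one. \Qed

\Sec{4. Non existence of a section}

\Sub{The configuration}

Draw on a sphere two great circles that cross at a point $o$. They bound four regions $D_1$, $D_2$, $D_3$, $D_4$, numbered counterclockwise around $o$. By connected sums, put seven holes in $D_1$, three in $D_2$, one in $D_3$ and three in $D_4$. Outside the holes, add $k$ handles to $D_1$ and $g-15k\geq k$ handles to $D_3$. We obtain a surface of genus $g$, which we identify with $M$. The two sectors
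$$V=D_1\cup D_2,\qquad V'=D_4\cup D_1$$
satisfy the hypotheses of Section 3. Write $\Omega$ and $\Omega'$ for their domains.

Choose tethers to distinct holes, meeting only at $o$:
$$a_{-3}<a_{-2}<\dots<a_3\ \hbox{ in }D_1,\qquad b_1<b_2<b_3\ \hbox{ in }D_2,\qquad y\ \hbox{ in }D_3.$$
Fix $\lambda_0\in\LL(a_0,y)$. It is a crossing line with origin $a_0$ both for $V$ and for $V'$. Its two rays are initial parts of the same line, so one of them is included in the other. Nothing in the definition of the domains and of the rays depends on the orientation. Reversing it exchanges the roles of $V$ and $V'$, of $D_2$ and $D_4$, and of $a_i$ and $a_{-i}$. So we can suppose that the ray $\rho_0$ of $\lambda_0$ in $\Omega$ satisfies
$$\rho_0\subset\Omega'.\eqno(1)$$
From now on, the rays and the orders are those of $V$ and $V^*$, unless otherwise stated. In $V^*$, the tethers of $D_4$ precede those of $D_3$.

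We need a few auxiliary objects.

\Item{-} Let $V_0\subset D_1$ be a thin sector around $a_{-2}$, $a_{-1}$ and their holes. Applying powers of its boundary twist to $a_{-1}$, we get tethers $x_1$, $x_2$, $x_3$ of $V_0$ such that $a_{-1}<x_1<x_2<x_3<a_0$.

\Item{-} Using the boundary twists of $D_3$ and $D_4$, we choose tethers $y_1<y_2<y_3<y$ of $D_3$ and tethers $w_1<w_2<w_3$ of $D_4$.

\Item{-} Let $V_1\subset V$ be a sector that contains $a_0,\dots,a_3,b_1,b_2$ and the $k$ handles of $D_1$, and that meets $V_0$, $a_{-3}$ and $b_3$ only at $o$. By Lemma 2.2 there is $f_1\in N(V_1)$ such that $f_1a_0>b_2$. It fixes $a_{-3}$, $b_3$, the $x_i$ and all the tethers of $V^*$.

\Item{-} Let $V_2\subset D_1$ be a sector that contains $a_{-2},\dots,a_1$ and the $k$ handles of $D_1$, and that meets $a_{-3}$, $a_2$ and $a_3$ only at $o$. By Lemma 2.2 there is $f_2\in N(V_2)$ such that $f_2a_1<a_{-2}$. It fixes $a_{-3}$, $a_2$, $b_3$ and all the tethers of $V^*$. It preserves both $\Omega$ and $\Omega'$.

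\medskip
Choose lines
$$\lambda\in\LL(x_1,y_1),\qquad\nu\in\LL(a_{-1},b_1),\qquad\lambda_1\in\LL(a_1,w_1),$$
and set $\rho_1=\rho(\lambda_1)$. The line $\nu$ is a guard of $V$. For the sector $V'$, both $\lambda$ and $\nu$ are crossing lines. Their origins satisfy $a_{-1}<x_1$, and $y_1$ precedes $b_1$ in the clockwise order of $V'^*$. Proposition 3.5, applied to $V'$, gives a point
$$z\in\overline{\lambda^-}\cap\overline{\nu^+}\cap(\HH\setminus\Omega').\eqno(2)$$
It belongs to $\Omega$ because $\nu$ is a guard of $V$.

Observe that condition {\bf i)} of Lemma 3.6 is satisfied by $z$, for $f=f_1$ and for $f=f_2$. Indeed the edges $(a_{-3},b_3)$ and $(a_{-1},b_1)$ are independent, so that $(a_{-3},b_3)\ll(a_{-1},b_1)$. The first one is fixed by $f$. So the whole orbit of $z$ lies in $\nu_0^+$, where $\nu_0\in\LL(a_{-3},b_3)$ is a guard of $V$.

\Sub{The position of the point $z$}

\Stat{Lemma 4.1}{One has $z\in\rho_0^-$.}

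\Proof For every $i\in\Z$, the line $f_1^i(\lambda)$ belongs to $\LL(x_1,y_1)$ and the line $f_1^i(\lambda_0)$ belongs to $\LL(f_1^ia_0,y)$. By Lemma 3.1,
$$(x_1,y_1)\ll(x_2,y_2)\ll(x_3,y_3)\ll(f_1^ia_0,y).$$
Fix a line for each of the two middle edges. The orbit of $z$ lies on the negative side of the first one, and all the $f_1^i(\lambda_0)$ lie on the positive side of the second one. These two sides have disjoint closures. So Lemma 3.6 gives $j\geq1$ such that $z$ is on the same side of $\rho_0$ and of $\rho(f_1^j(\lambda_0))$.

The edges $(a_{-1},b_1)$ and $(b_2,y_1)$ are independent, so $\nu\cup\nu^+$ lies on the negative side of every line of $\LL(b_2,y_1)$. As $f_1^ja_0>b_2$, one has $(b_2,y_1)\ll(f_1^ja_0,y)$. Thus $\nu\cup\nu^+$ is a connected subset of $\Omega$, disjoint from $f_1^j(\lambda_0)$, and adjacent to points of $J_V$ that precede $f_1^ja_0$. It is therefore included in $\rho(f_1^j(\lambda_0))^-$, and it contains $z$. \Qed

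\Stat{Lemma 4.2}{One has $\rho_1\subset\Omega'$ and $z\in\rho_1^+$.}

\Proof For every $i\in\Z$ one has $f_2^ia_1<a_2$, and Lemma 3.1 gives
$$(f_2^ia_1,w_1)\ll(a_2,w_2)\ll(a_3,w_3).$$
Fix $\lambda_2\in\LL(a_2,w_2)$ and $\lambda_3\in\LL(a_3,w_3)$. In the sector $V'$ there is a step $w_3\to a_3$. So $\lambda_3$, read from $w_3$ to $a_3$, is a guard of $V'$, and $\lambda_3^-\subset\Omega'$. In particular $\rho_1\subset\Omega'$.

The map $f_2$ preserves $\Omega'$, so the orbit of $z$ stays outside $\Omega'$ and lies in $\overline{\lambda_3^+}$. All the lines $f_2^i(\lambda_1)$ lie in $\lambda_2^-$. By Lemma 3.6 there is $j\geq1$ such that $z$ is on the same side of $\rho_1$ and of $\rho(f_2^j(\lambda_1))$.

One has
$$(f_2^ja_1,w_1)\ll(a_{-2},w_2)\ll(a_{-1},b_1),$$
by Lemma 3.1 for the first relation and by independence for the second one. Thus $\nu\cup\nu^+$ is a connected subset of $\Omega$, disjoint from $f_2^j(\lambda_1)$, and adjacent to points of $J_V$ that follow $f_2^ja_1$. It is included in $\rho(f_2^j(\lambda_1))^+$, and it contains $z$. \Qed

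\Sub{The contradiction}

\noindent{\it Proof of Theorem A.}\enskip As $a_0<a_1$, Proposition 3.4 tells us that the open set $W=\rho_0^-\cap\rho_1^+$ is relatively compact in $\Omega$. So its frontier is included in $\rho_0\cup\rho_1$, and hence in $\Omega'$, by (1) and Lemma 4.2. It follows that $W\setminus\Omega'$ is compact and is open in $\HH\setminus\Omega'$. By (2), Lemma 4.1 and Lemma 4.2, this set contains $z$. This contradicts Lemma 3.2 for the sector $V'$. So there is no section over $N$.

Now let $N'$ be a subgroup of index $n$ in $N$, and let $\varphi\in N$ be the element given by the hypothesis. The group $N'$ contains the $n!$-th power of every element of $N$, so it contains the normal closure of $\varphi^{n!}$ in $\MCG(M)$. This power is not trivial, because the mapping class group of a surface with boundary is torsion free. By what precedes, this normal closure is not realizable, and neither is $N'$. \Qed

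\noindent{\it Proof of Corollary B.}\enskip In a subsurface of genus $2$ with connected boundary, choose two curves that bound one holed tori and intersect essentially. Their Dehn twists belong to the Torelli group and generate a free group of rank two. So every term of the derived series of the Torelli group contains a non trivial element supported in this subsurface. Each of the groups listed in {\bf i)} is normal and contains such a term. We apply Theorem A with $k=2$.

The assertion {\bf ii)} is the case $k=1$ of Theorem A. Finally, the classes supported in a one holed torus contain a free group of rank two. Under the hypothesis of {\bf iii)}, this free group meets $N$ non trivially, and we apply Theorem A with $k=1$ again. \Qed

\end{document}
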